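\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\I{\mathbb{I}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}
\def\P{\mathcal{P}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\D{\mathcal{D}}
\def\A{\mathbf{A}}
\def\x{\times}
\def\Diff{\mathrm{Diff}}
\def\Conf{\mathrm{Conf}}
\def\tr{\operatorname{tr}}

\title{Satellites, wheels, and the finite-type cohomology of long knots}
\author{Claude}
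\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Embedding calculus gives a spectral sequence whose classes evaluate to rational cohomology classes of the space of long knots in $\R^3$. In degree zero, evaluation is injective and yields the finite-type invariants. We show that when all degrees are counted, almost everything lies in the kernel. For large $n$, the classes of order at most $n$ that survive the spectral sequence span a space of dimension at least $n!/7^n$, while their images span a space of dimension at most $n!\,(C/\log n)^n$. In particular, the kernel is not a finitely generated ideal. The proof generates the homology of the space of knots by satellite operations and the Fox--Hatcher operator, and then counts the resulting cycles using Jacobi diagrams.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the space $\K$ of long knots in $\R^3$ and the part of its cohomology that comes from embedding calculus. Coefficients are rational throughout. Sinha's cosimplicial model \cite{Sinha:Top} for the Taylor tower of $\K$ has a cohomology spectral sequence. It converges to a graded algebra $\T$, which is filtered by {\em order} and has an evaluation map:
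\[
\T_0 \subset \T_1 \subset \T_2 \subset \dots \subset \T \xrightarrow{\ ev^*\ } H^*\K .
\]
For long knots in $\R^d$ with $d\geq 4$, the corresponding map is an isomorphism. For $d=3$ it cannot be onto, since $H^0\K$ has uncountable dimension. We call its image the {\em finite-type cohomology} of $\K$, and we ask how much of $\T$ survives evaluation.

The source of $ev^*$ is combinatorial. Turchin \cite{Turchin:Other} identified the second page of the spectral sequence with the first page of Vassiliev's \cite{Vassiliev}. The spectral sequence collapses there, by work of Lambrechts, Turchin, and Voli\'c \cite{LTV} for $d\geq 4$ and of Songhafouo Tsopm\'en\'e \cite{ST} and Moriya \cite{Moriya:2015} for $d=3$. The target has been described by $3$-manifold methods, in work of Hatcher \cite{Hatcher:Knots}, Budney \cite{Budney:Cubes, Budney:Top}, and Budney and Cohen \cite{BC}. Budney \cite{Budney:Top} posed the problem of relating the two descriptions.

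In degree zero, theorems of Kontsevich \cite{Kontsevich} and Voli\'c \cite{Volic} show that $ev^*$ is injective, with image the finite-type invariants. Likewise, Kosanovi\'c \cite{Kosanovic} showed that every path component of every stage of the tower contains a knot. In degree one, the first class was shown to be nontrivial by Vassiliev \cite{Vassiliev:Comb} modulo $2$ and by Sakai \cite{Sakai:Integral} over $\R$, and Mortier \cite{Mortier} has found further $1$-cocycles. Koytcheff and Zhang \cite{KZ} made Budney's little $2$-cubes action compatible with an action on the tower. They used this to detect a Browder bracket, and they proposed realizing more classes in the same way. Whether every class on the last page is nontrivial on $\K$ is recorded as an open question by Moriya \cite[\S1]{Moriya:2025}.

Our first main result bounds the finite-type cohomology in all degrees at once.

\begin{mainthm}
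\label{T:A}
There is a constant $C$ such that for all $n \geq 2$,
\[
\dim ev^*(\T_n) \leq n! \left(\frac{C}{\log n}\right)^n .
\]
\end{mainthm}

The source of $ev^*$ is much larger than this. So the answer to the question is negative, and the classes that do survive evaluation are the exceptional ones.

\begin{mainthm}
\label{T:B}
For all sufficiently large $n$, we have $\dim \T_n \geq n!/7^n$ and therefore
\[
\frac{\dim (\T_n \cap \ker ev^*)}{\dim \T_n} \geq 1 - \left(\frac{7C}{\log n}\right)^n .
\]
Moreover, $\ker ev^*$ is not contained in any finitely generated proper ideal of $\T$.
\end{mainthm}

Theorem \ref{T:A} rests on the following description of the homology of the space $\K^{fr}$ of framed long knots. The operations in it are defined in Sections \ref{S:patterns} and \ref{S:torus}. Its first assertion is assembled from results of Hatcher, Budney, and Sakai.

\begin{mainthm}
\label{T:C}
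The homology $H_*\K^{fr}$ is generated by satellite operations and the Fox--Hatcher operator. If a class is built by these operations from singular patterns with more than $n$ double points in total, then $ev^*(\T_n)$ vanishes on it.
\end{mainthm}

Theorem \ref{T:C} reduces Theorem \ref{T:A} to counting trees whose nodes carry Jacobi diagrams. Two observations make this count small. First, the Fox--Hatcher operator nearly commutes with cabling, so consecutive diagrams in a tree are joined along a prescribed number of interchangeable legs. Second, the IHX relation makes the edges that meet a cycle interchangeable, modulo diagrams with a shorter cycle. In both cases an ordering is replaced by a set partition, and a factorial is replaced by a Bell number. Some such saving is needed already in degree zero. Zagier's bound \cite{Zagier} there is roughly $n!\,(6/\pi^2)^n$, which exceeds our lower bound for $\dim\T_n$.

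Finally, we mention related work and two limitations. The lower bound for $\dim \T_n$ is essentially known. It can be extracted from Turchin's Euler characteristics \cite{Turchin:Hodge}, and Borinsky \cite{Borinsky} proved precise asymptotics for the closely related commutative graph complex. We include a short proof. The filtration in Section \ref{S:weight} adapts to families an idea used in \cite{BCKS}, namely that a few points cannot see many disjoint modifications of a knot. Our argument is a count, so it does not exhibit an element of the kernel. It also concerns the evaluation map of embedding calculus. Vassiliev's spectral sequence has an isomorphic last page \cite{Moriya:2025}, but the compatibility of the two maps to $H^*\K$ is only conjectured there, and we do not prove it.

\subsection{Organization of the paper}
In Section \ref{S:operations}, we define $\T$ and the operations on $H_*\K^{fr}$, and we show that these operations generate.
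In Section \ref{S:weight}, we filter $H_*\K^{fr}$ and complete the proof of Theorem \ref{T:C}.
In Section \ref{S:diagrams}, we find a spanning set for an associated graded space.
In Section \ref{S:counting}, we count that set and prove Theorem \ref{T:A}.
In Section \ref{S:applications}, we prove Theorem \ref{T:B}.
Section \ref{S:future} lists some remaining questions.

\section{Spaces of knots and operations on their homology}
\label{S:operations}

We fix the definitions of $\T$ and $ev^*$ in Section \ref{S:model}. Satellite operations are described in Section \ref{S:patterns}, and the Fox--Hatcher and Gramain operators in Section \ref{S:torus}. In Section \ref{S:generation}, we show that they generate all of the homology.

\subsection{The cosimplicial model and the evaluation map}
\label{S:model}

Let $X^\bullet$ be Sinha's cosimplicial model for $\K$ \cite{Sinha:Top}. The space $X^p \simeq \Conf_p(\R^3) \x (S^2)^p$ is a compactified space of configurations with unit tangent vectors. There are maps $ev_p : \K \x \Delta^p \to X^p$ compatible with the cosimplicial structure. The value $ev_p(f; t_1, \dots, t_p)$ depends only on the germs of $f$ at $t_1, \dots, t_p$.

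Let $\T^k$ be the cohomology in degree $k$ of the total complex $\bigoplus_p C^{*+p}(X^p)$, and let $\T = \bigoplus_k \T^k$. For a cocycle $\alpha = (\alpha_p)$ and a singular cycle $z$ in $\K$, set
\begin{equation}
\label{Eq:pairing}
\langle ev^*\alpha, z \rangle := \sum_p \pm\, \alpha_p\bigl( (ev_p)_\# (z \x \Delta^p) \bigr),
\end{equation}
where $\x$ is the shuffle product of chains and the signs are those of the total complex.

The filtration by $p$ gives a spectral sequence $E_r^{-p,q}$ converging to $\T$. From the second page on, it vanishes unless $q=2m$ and $p \leq 2m$. We call $m$ the {\em order} and $k = 2m-p$ the {\em degree}. Accordingly, let $\T_n$ be the sum over $k$ of the spaces of classes in $\T^k$ represented by cocycles with $\alpha_p = 0$ for $p > 2n-k$. The spectral sequence collapses at the second page \cite{ST, Moriya:2015}; see also \cite[\S1]{Moriya:2025}. Hence
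\begin{equation}
\label{Eq:collapse}
\dim \T_n = \sum_{m \leq n} \sum_p \dim E_2^{-p,2m}.
\end{equation}

\subsection{Patterns and satellite operations}
\label{S:patterns}

Let $\I := [-1,1]$ and $Z := \I \x D^2$. As in \cite{Budney:Cubes, KZ}, let $\K^{fr}$ be the space of self-embeddings of $\R \x D^2$ which are the identity outside $Z$. We have $\K^{fr} \simeq \Z \x \K$, and restriction to the long axis is the projection. Put
\[
R := H_* \K^{fr}.
\]
Since $R \to H_*\K$ is onto, we may view $H^*\K$ as a space of functionals on $R$.

For $j \geq 0$, fix disjoint small copies $Z_1, \dots, Z_j$ of $Z$ in the interior of $Z$. Following Budney \cite{Budney:Splicing}, we call them {\em pucks}. The {\em wall} of a puck is its copy of $\I \x \partial D^2$. Join the walls to $\partial Z$ by disjoint parallel straight arcs. The complement in $Z$ of the walls and arcs is a handlebody with part of its boundary removed. Its fundamental group is free on loops $t_1, \dots, t_j$, where $t_i$ runs once through $Z_i$.

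\begin{definition}
A {\em $j$-pattern} is an element $P \in \K^{fr}$ whose image misses the walls and arcs. For $f_1, \dots, f_j \in \K^{fr}$, the {\em satellite} $P(f_1, \dots, f_j) \in \K^{fr}$ is $P$ followed by the map which is $f_i$ on $Z_i$ and the identity outside the pucks. Let $\P(j)$ be the vector space spanned by isotopy classes of $j$-patterns.
\end{definition}

We obtain {\em satellite operations} $\P(j) \otimes R^{\otimes j} \to R$. For example, $\P(0) = H_0 \K^{fr}$, and connected sum is given by a $2$-pattern. A composite of satellite operations is again a satellite operation, as one sees by moving the inner pucks to standard position. Moving the pucks around one another permutes the inputs.

The space $\P(j)$ is the linearization of the set $\mathcal{B}(j,1)$ of one-component bottom tangles in a handlebody, studied by Habiro and Massuyeau \cite{HM}. It has the Vassiliev--Goussarov filtration, in which $\P^m(j)$ is spanned by alternating sums over $m$ independent crossing changes or framing changes. In particular, the resolution of a singular pattern with $m$ double points lies in $\P^m(j)$. Filtration degrees add under composition.

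\subsection{The Fox--Hatcher and Gramain operators}
\label{S:torus}

Let $V = S^1 \x D^2 \subset S^3$ be a standard neighborhood of a great circle, and identify $Z$ with a segment of $V$. Let $\E$ be the space of orientation-preserving embeddings $V \to S^3$. Extending $f \in \K^{fr}$ by the identity gives $\overline{f} \in \E$, and the resulting map
\[
\K^{fr} \longrightarrow \E/SO(4)
\]
is a weak equivalence \cite{Hatcher:Knots, BC, Sakai:BV}. The torus $S^1 \x S^1$ acts on $V$ by rotating the two factors, so it acts on $\E/SO(4)$ by precomposition. The two circles give operators of degree one on $R$. The first is the {\em Fox--Hatcher operator} $\Phi$, and the second is the {\em Gramain operator} $\Gamma$.

Precomposition with an embedding of $V$ into its own interior also acts on $R$. It agrees with the operation of a $1$-pattern, obtained by opening the embedded solid torus at a point outside $Z$. Let $u$ and $\psi$ be the operations given in complex coordinates by
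\[
(z,w) \mapsto (z, \ zw/2) \qquad \text{and} \qquad (z,w) \mapsto \bigl(z^2, \ z(2+w)/4\bigr).
\]
Thus $u$ changes the framing by one, and $\psi$ is a $2$-cable. Put $e := u-1 \in \P^1(1)$.

\begin{lemma}
\label{L:relations}
We have $\Phi u = u(\Phi + \Gamma)$, $\ \Gamma u = u \Gamma$, and $\ \Phi \psi = \psi (2\Phi + \Gamma)$. Consequently, for $r \geq 1$,
\begin{equation}
\label{Eq:e-power}
\Gamma = u^{-1}(\Phi e - e \Phi) \qquad \text{and} \qquad \Phi e^r = r e^{r-1} \Phi e - (r-1) e^r \Phi .
\end{equation}
\end{lemma}

\begin{proof}
The circle $\lambda \mapsto (\lambda^a, \lambda^b)$ acts on $R$ by $a\Phi + b\Gamma$. The first embedding carries the actions of $(\lambda, 1)$ and $(1,\lambda)$ to those of $(\lambda, \lambda)$ and $(1,\lambda)$. The second carries the action of $(\lambda, 1)$ to that of $(\lambda^2, \lambda)$. This proves the three relations. They show that $\Phi e - e\Phi = u\Gamma$ commutes with $e$, which gives \eqref{Eq:e-power}.
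\end{proof}

\subsection{Generation of the homology}
\label{S:generation}

\begin{definition}
Let $G^m \subset R$ be spanned by the classes obtained by iterating $\Phi$ and satellite operations, starting from $0$-patterns, where the filtration degrees of all the elements of the spaces $\P(j)$ that are used add up to at least $m$.
\end{definition}

\begin{proposition}
\label{P:generation}
We have $G^0 = R$.
\end{proposition}

\begin{proof}
The subspace $G^0$ is closed under $u^{\pm 1}$, under connected sum, and, by \eqref{Eq:e-power}, under $\Gamma$. Sakai \cite{Sakai:BV} proved that $\Phi$ makes $R$ a BV-algebra whose bracket is the Browder bracket of Budney's cubes action. That is, $[x,y]$ is a signed sum of $\Phi(xy)$, $\Phi(x)y$, and $x\Phi(y)$. So $G^0$ is closed under this bracket too.

Let $\K_f$ be the component of $f$ in $\K^{fr}$. We show that $H_*\K_f \subset G^0$ by induction on the number of pieces in the JSJ decomposition of the exterior of $f$. The framing does not matter. We use the description of $\K_f$ due to Hatcher and Budney, in the form given in \cite[\S\S2--3]{Budney:Top}. The component of an unknot is contractible. In general $\K_f$ is aspherical, and its fundamental group is the mapping class group $M_f$ of the exterior relative to its boundary.

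If $f$ is a sum of $j \geq 2$ prime knots $f_i$, then the cubes action $\mathcal{C}_2(j) \x \prod_i \K_{f_i} \to \K_f$ is a finite covering up to homotopy \cite{Budney:Cubes}. It is therefore onto in rational homology. Since $H_*\mathcal{C}_2(j)$ is spanned by products of iterated brackets \cite{Cohen}, the claim follows.

If $f$ is prime, write $f = P(f_1, \dots, f_j)$, where the $f_i$ are the companions attached to the JSJ piece $Y$ next to the knot, and $j \geq 0$. There is an exact sequence
\[
1 \to \prod_i M_{f_i} \to M_f \to \pi_0 \Diff(Y \text{ rel } \partial_0 Y),
\]
where $\partial_0 Y$ is the boundary of the exterior of $f$. The first map extends diffeomorphisms by the identity, so it is the map induced by $P$. The Dehn twists along $\partial_0 Y$ are central in $M_f$, and they are the orbits of our torus action. If $Y$ is Seifert fibered, the image of $M_f$ in the last group is infinite cyclic and generated by the meridional twist. If $Y$ is hyperbolic, the last group is free abelian of rank two and contains the twists with finite index. Let $T$ be the Gramain circle in the first case and the whole torus in the second. Then $T \x \prod_i \K_{f_i} \to \K_f$ is a finite covering up to homotopy, and the claim follows again.
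\end{proof}

\section{The weight filtration}
\label{S:weight}

In this Section, we finish the proof of Theorem \ref{T:C}. We measure a cycle by the number of points of a knot that one must look at in order to notice it. Section \ref{S:weight-def} compares this number with the order, and Section \ref{S:weight-ops} follows it through our operations.

\subsection{The definition of weight}
\label{S:weight-def}

A singular $k$-simplex in $\K^{fr}$ is a map with domain $\Delta^k \x Z$, so it can be restricted to $\Delta^k \x U$ for any $U \subset Z$.

\begin{definition}
A $k$-chain in $\K^{fr}$ is {\em invisible} on $U$ if restricting its simplices gives zero in the vector space with basis the set of maps $\Delta^k \x U \to \R^3$. It has {\em weight at least $w$} if every subset of $Z$ with fewer than $w$ points has a neighborhood on which it is invisible. Let $F^m \subset R$ be the graded subspace which in degree $k$ consists of the classes represented by cycles of weight at least $2m-k$.
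\end{definition}

The condition is empty for $w \leq 0$, so $F^0 = R$. We use the same terms for chains in $\E$. By compactness, a chain of weight at least $w$ has a {\em Lebesgue number} $\delta > 0$: it is invisible on every union of fewer than $w$ sets of diameter less than $\delta$.

\begin{lemma}
\label{L:annihilate}
The classes in $ev^*(\T_n)$ vanish on $F^{n+1}$.
\end{lemma}

\begin{proof}
Let $z$ be a $k$-cycle of weight greater than $2n-k$, and let $\alpha$ be a cocycle of degree $k$ with $\alpha_p = 0$ for $p > 2n-k$. Barycentric subdivision is a natural chain map which is naturally homotopic to the identity. So we may subdivide every $\Delta^p$ in \eqref{Eq:pairing} the same number of times without changing the sum. Let $\sigma$ be a simplex of a sufficiently fine subdivision, with $p \leq 2n-k$. For a simplex $s$ of $z$, the chain $(ev_p)_\#(s \x \sigma)$ depends only on the restriction of $s$ to a union of $p$ short intervals determined by $\sigma$. Since $z$ is invisible there, $(ev_p)_\#(z \x \sigma) = 0$.
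\end{proof}

\subsection{Compatibility with the operations}
\label{S:weight-ops}

An {\em $N$-fold difference} of patterns is a sum $\pi = \sum_{\epsilon \in \{0,1\}^N} (-1)^{|\epsilon|} P_\epsilon$ with the following property. There are disjoint closed segments $A_1, \dots, A_N$ of $Z$ such that $P_\epsilon$ is independent of $\epsilon$ outside their union and depends only on $\epsilon_l$ on $A_l$. We call $\pi$ {\em exterior} if all the sets $P_\epsilon(A_l)$ miss the pucks.

\begin{lemma}
\label{L:difference}
Let $\pi$ be an $N$-fold difference of $j$-patterns, and let $z_i$ be a cycle of weight at least $w_i \geq 0$ for $i = 1, \dots, j$. Then $\pi(z_1 \x \dots \x z_j)$ has weight at least $N$. If $\pi$ is exterior, it has weight at least $N + \sum_i w_i$.
\end{lemma}

\begin{proof}
On the complement of any $A_l$, the terms cancel in pairs. A set of fewer than $N$ points misses some $A_l$, which proves the first claim.

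If $\pi$ is exterior, then the sets $P_\epsilon^{-1}(Z_i)$ and the restrictions of $P_\epsilon$ to them do not depend on $\epsilon$. These sets are disjoint from each other and from the $A_l$. Suppose that $S$ meets every $A_l$ and has fewer than $N + \sum_i w_i$ points. Then for some $i$, the set $P_\epsilon(S) \cap Z_i$ has fewer than $w_i$ points, so $z_i$ is invisible on an open neighborhood $U_i$ of it in $Z_i$. The complement of $P_\epsilon^{-1}(Z_i \setminus U_i)$ is a neighborhood of $S$. On it, $P_\epsilon(f_1, \dots, f_j)$ depends on $f_i$ only through $f_i|_{U_i}$. The second claim now follows from the naturality of the shuffle product.
\end{proof}

\begin{lemma}
\label{L:pattern-weight}
If $\pi \in \P^m(j)$ and $x_i \in F^{m_i}$, then $\pi(x_1, \dots, x_j) \in F^{m + m_1 + \dots + m_j}$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:difference}, it suffices to show that $\P^m(j)$ is spanned by exterior $2m$-fold differences. Crossing and framing changes take place in small balls, which we may move off the pucks.

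At a crossing, put one strand at height $3$ or $1$, and put the other independently at height $0$ or $2$. The first strand is on top in exactly three of the four cases. So up to sign and isotopy, a crossing change is a $2$-fold difference. For a framing change, we use the identity
\[
u - 1 = \tfrac12 (u - u^{-1}) + \tfrac12 u^{-1}(u-1)^2 .
\]
Here $u-u^{-1}$ is a crossing change at a kink, and $(u-1)^2$ is a $2$-fold difference.
\end{proof}

\begin{lemma}
\label{L:FH-weight}
We have $\Phi(F^m) \subset F^m$.
\end{lemma}

\begin{proof}
Let $z$ be a cycle of weight at least $w \geq 2$. Since $\Phi$ raises degree by one, we must represent $\Phi[z]$ by a cycle of weight at least $w-1$. The cycle $\overline{z}$ in $\E$ also has weight at least $w$. Let $\delta$ be a Lebesgue number for it. Choose a closed ball $O \subset V$ of diameter less than $\delta/2$, centered on the core circle outside $Z$.

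We first open closed knots into long ones by a rule that looks only at $O$. Let $\phi$ be a M\"obius contraction of $S^3$ toward the center of $O$, whose repelling point lies on the core in the interior of $Z$. It preserves the core. Choose it to carry the closure of $S^3 \setminus Z$ into the interior of $O$. By shrinking the meridian disks of $Z$ away from its two ends, we obtain $\kappa_0 \in \K^{fr}$ such that $\kappa := \phi \circ \overline{\kappa_0}$ maps $V$ into $V$. Then $\kappa$ is a tubular neighborhood of the core with the standard framing, so it is isotopic to the identity. If $g \in \E$ is the identity on $O$, then $\phi^{-1} g \kappa$ is the identity on $V \setminus Z$. It also maps $Z$ into $Z$, because $g$ is injective and fixes $\phi(S^3 \setminus Z)$ pointwise.

The restriction map from $\Diff^+(S^3)$ to the space of orientation-preserving embeddings $O \to S^3$ is a fibration. It is a weak equivalence, since $\Diff^+(S^3) \simeq SO(4)$ \cite{Hatcher:Smale}. On singular simplicial sets it therefore has a section $\sigma$. The formula
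\[
\overline{\nu(g)} := \phi^{-1} \circ \sigma(g|_O)^{-1} \circ g \circ \kappa
\]
defines a simplicial map $\nu$ from the singular set of $\E$ to that of $\K^{fr}$. Its composite to $\E/SO(4)$ is homotopic to the projection, because $\kappa$ is isotopic to the identity and $\Diff^+(S^3) \simeq SO(4)$. The restriction of a simplex $\nu(g)$ to a set $U$ depends only on the restriction of $g$ to $\kappa(U) \cup O$.

Now write the fundamental cycle of the first circle of our torus as a sum of arcs $\alpha$, each so short that it moves every point of $V$ along a path of diameter less than $\delta/2$. Let $\alpha \cdot \overline{z}$ be the image of $\alpha \x \overline{z}$ under the action. Then $\sum_\alpha \nu_\#(\alpha \cdot \overline{z})$ represents $\Phi[z]$. Let $U$ be a small neighborhood of a set of fewer than $w-1$ points. The set swept out by $\kappa(U) \cup O$ along any one $\alpha$ is a union of fewer than $w$ sets of diameter less than $\delta$, so $\overline{z}$ is invisible on it. Hence each $\nu_\#(\alpha \cdot \overline{z})$ is invisible on $U$.
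\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}]
The first assertion is Proposition \ref{P:generation}. Lemmas \ref{L:pattern-weight} and \ref{L:FH-weight} give $G^m \subset F^m$ for all $m$, so the second assertion follows from Lemma \ref{L:annihilate}.
\end{proof}

\section{Trees of Jacobi diagrams}
\label{S:diagrams}

Fix $n$, and define
\[
\G := \bigoplus_{m = 0}^n \G_m, \qquad \text{where} \quad \G_m := (G^m + F^{n+1})/(G^{m+1} + F^{n+1}).
\]
Since $G^0 = R$ and $G^{n+1} \subset F^{n+1}$, Lemma \ref{L:annihilate} gives
\begin{equation}
\label{Eq:reduction}
\dim ev^*(\T_n) \leq \dim R/F^{n+1} = \dim \G,
\end{equation}
provided that the right side is finite, as we will see. In Section \ref{S:inputs}, we describe the satellite operations on $\G$ by diagrams. In Section \ref{S:expressions}, we use them to span $\G$.

\subsection{Diagrams with inputs}
\label{S:inputs}

By Lemmas \ref{L:pattern-weight} and \ref{L:FH-weight}, the operator $\Phi$ and the graded spaces $\A(j) := \bigoplus_m \P^m(j)/\P^{m+1}(j)$ act on $\G$. By \eqref{Eq:e-power}, $\Gamma$ maps $G^m$ into $G^{m+1}$. So Lemma \ref{L:relations} gives
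\begin{equation}
\label{Eq:commute}
\Phi \psi = 2 \psi \Phi \qquad \text{on } \G.
\end{equation}
This is an analogue for knots of Loday's relation \cite{Loday} between Connes' operator and the power operations.

Habiro and Massuyeau \cite[Theorem 1.3]{HM} identify $\A(j)$, compatibly with composition and with permutations of the inputs, with a space of Jacobi diagrams. These are diagrams on an arc whose edges and arc carry {\em beads} from the group ring of the free group $\langle t_1, \dots, t_j \rangle$. The relations are STU and the holonomy relations, which multiply adjacent beads and slide a group element across a vertex. The space is spanned by chord diagrams with all their beads on the arc. Such a diagram corresponds to the resolution of a singular pattern in the homotopy class prescribed by the beads.

Let $I^N \subset \A(j)$ be spanned by the diagrams with at least $N$ beads from the augmentation ideal.

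\begin{lemma}
\label{L:beads}
The subspace $I^{2n+2}$ acts by zero on $\G$.
\end{lemma}

\begin{proof}
Sliding a bead of the augmentation ideal across a vertex gives a sum of terms that each contain such a bead. So $I^N$ is spanned by chord diagrams with all beads on the arc, of which $N$ have the form $t-1$ for a group element $t$ and the rest are group elements. Realize these $N$ beads by $N$ disjoint optional detours of a singular pattern, away from its double points. The resolution is then a combination of $N$-fold differences. By Lemma \ref{L:difference}, its values have weight at least $N$. For $N = 2n+2$, they lie in $F^{n+1}$.
\end{proof}

\begin{definition}
A {\em $j$-diagram} is a vertex-oriented unitrivalent graph whose legs are of two kinds: {\em outputs}, which are unlabeled, and {\em inputs}, each of which has a color in $\{1, \dots, j\}$. Every component must have an output. A {\em strut} is a component which is a single edge between two outputs. A diagram with $v$ trivalent vertices, $h$ outputs, and $a$ inputs has {\em order} $(v+h-a)/2$. Let $\D(j)$ be the span of the $j$-diagrams modulo the AS and IHX relations.
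\end{definition}

\begin{lemma}
\label{L:diagrams}
There is an order-preserving surjection $\D(j) \to \A(j)/I^{2n+2}$, compatible with permutations of the colors. Let $D$ be a diagram with $h$ outputs and $a_i$ inputs of color $i$. Its operation on $\G$ has the following properties.
\begin{enumerate}
\item[(a)] We have $\psi D(x_1, \dots, x_j) = 2^h D(x_1, \dots, x_j)$ and $D(\dots, \psi x_i, \dots) = 2^{a_i} D(\dots, x_i, \dots)$.
\item[(b)] The composite $eD$ is a nonzero multiple of the disjoint union of $D$ and a strut, plus a combination of diagrams with fewer than $h+2$ outputs. Every term has the same inputs as $D$ and at most one more strut.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{A}(j)$ be the span of the $j$-diagrams whose outputs are attached to an arc, modulo STU, AS, and IHX. Averaging over all orders of the outputs gives the Poincar\'e--Birkhoff--Witt isomorphism $\chi : \D(j) \to \mathcal{A}(j)$ \cite{BN}; the inputs play no role in its proof.

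We map $\mathcal{A}(j)$ to $\A(j)/I^{2n+2}$ by inverting the usual hair expansion of beads. A maximal hanging tree whose leaves are all inputs is a Lie word in the colors. Erase it, and at its point of attachment put the bead obtained by evaluating that word on $\log t_1, \dots, \log t_j$. The series are finite modulo $I^{2n+2}$. The relations that involve an erased edge hold because these beads are primitive and a bracket of words goes to the commutator of the beads. The map preserves order. It is onto because $t_i = \exp(\log t_i)$ and all beads can be put on the arc.

Precomposition with $\psi$ in the $i$-th input replaces $t_i$ by $t_i^2$, so it doubles $\log t_i$. Postcomposition with $\psi$ sums over all lifts of the legs on the arc to its connected double. This multiplies $\chi(D)$ by $2^h$, as in \cite{BN}, and (a) follows.

Postcomposition with $e$ multiplies by $\pm\frac12$ times an isolated chord. To apply $\chi^{-1}$ to the product, one reorders legs by the STU relation. Each correction term joins two outputs at a new vertex. This lowers the number of outputs and cannot create a strut, which proves (b).
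\end{proof}

\subsection{Expressions}
\label{S:expressions}

\begin{definition}
\label{D:expression}
An {\em expression} is a finite rooted tree with a diagram $D_x$ at each node $x$, whose colors are the children of $x$. Write $h_x$ for the number of outputs of $D_x$. We require that
\begin{enumerate}
\item for each child $y$ of $x$, the diagram $D_x$ has exactly $h_y - 1$ inputs of color $y$, and
\item each diagram other than the one at the root has at most one strut.
\end{enumerate}
The {\em order} of an expression is the sum of the orders of its diagrams. Its {\em value} in $\G$ is defined recursively as $D(\Phi y_1, \dots, \Phi y_j)$, where $D$ is the root diagram and the $y_i$ are the values of the branches at the root.
\end{definition}

Up to sign, the value does not depend on how the children of each node are ordered.

\begin{proposition}
\label{P:span}
The space $\G_m$ is spanned by the values of the expressions of order $m$.
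\end{proposition}

\begin{proof}
Values are homogeneous, so it suffices to show that they span $\G$. We use induction on homological degree. Since composites of satellite operations are satellite operations, $\G$ is spanned by the elements $\pi(\Phi y_1, \dots, \Phi y_j)$ with $j \geq 0$ and $\pi \in \A(j)$. Each $y_i$ has smaller degree, so we may take it to be the value of an expression.

By Lemma \ref{L:diagrams}(b) and induction on the number of outputs, every diagram is a combination of terms $e^r D'$, where $D'$ has the same inputs and no struts. So we may assume that $y_i = e^r y$, where $y$ is the value of an expression with no struts at the root. By \eqref{Eq:e-power}, $\Phi y_i$ is a combination of powers of $e$ applied to $\Phi y$ and $\Phi(ey)$. We absorb these powers of $e$ into $\pi$. By Lemma \ref{L:diagrams}(b) again, we may now assume that each $y_i$ is the value of an expression with at most one strut at the root.

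Finally, we may take $\pi$ to be a diagram $D$. If the root diagram for $y_i$ has $h_i$ outputs, then $\psi y_i = 2^{h_i} y_i$. Hence $\psi \Phi y_i = 2^{h_i - 1} \Phi y_i$ by \eqref{Eq:commute}. By Lemma \ref{L:diagrams}(a), $D(\Phi y_1, \dots, \Phi y_j)$ vanishes unless $D$ has $h_i - 1$ inputs of color $i$ for every $i$.
\end{proof}

\section{The size of the finite-type cohomology}
\label{S:counting}

We now prove Theorem \ref{T:A}. In Section \ref{S:wheels}, we use the IHX relation to forget the order of the edges around certain cycles. In Section \ref{S:shapes}, we count what remains.

\subsection{Wheels and shapes}
\label{S:wheels}

A {\em marking} of an expression is a family of vertex-disjoint cycles in its diagrams, which we call {\em wheels}. It is {\em full} if every cycle in every diagram meets a wheel. The {\em shape} of a fully marked expression is the isomorphism class of the object obtained by collapsing each wheel to a distinguished vertex and forgetting the vertex orientations.

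Suppose that a component of a diagram is a tree, other than a strut, whose legs are all outputs. Two of its legs then meet at a vertex, so the diagram vanishes by AS. We discard the expressions with such a component. Let $S_m$ be the number of shapes of the remaining expressions of order $m$.

\begin{lemma}
\label{L:wheels}
We have $\dim \G_m \leq S_m$.
\end{lemma}

\begin{proof}
Choose one fully marked expression of each shape. Call a marking {\em better} than another if it has more wheels, or the same number of wheels and smaller total length. We show that the value of any marked expression is a combination of the chosen values and of values of expressions with better markings. The number of trivalent vertices will not change, so this process terminates, and the claim then follows from Proposition \ref{P:span}.

If the marking is not full, we add a wheel. If it is full, the expression differs from the chosen one of the same shape only in its vertex orientations and in the cyclic orders in which edges meet the wheels. Orientations affect only the sign. Two consecutive edges along a wheel are transposed by the IHX relation on the edge of the wheel between them. In the third term of that relation, the two edges meet at a vertex off the wheel. That wheel is then shorter by one and the others are unchanged, so the marking is better.
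\end{proof}

\subsection{Counting shapes}
\label{S:shapes}

Let $b_m$ be the $m$-th Bell number, so that $\sum_{J \geq 1} J^m/J! = \exp(1)\, b_m$ for $m \geq 1$ by Dobi\'nski's formula.

\begin{proposition}
\label{P:count}
There is a constant $C_1$ such that $S_m \leq C_1^m \, b_m$ for all $m \geq 0$.
\end{proposition}

\begin{proof}
Consider a shape of order $m$. Suppose that its tree has $k+1$ nodes and its root diagram has $h$ outputs. Let $v$ and $s$ be the total numbers of trivalent vertices (before collapsing) and of struts. Adding the orders of the diagrams and using the two conditions in Definition \ref{D:expression}, we get
\begin{equation}
\label{Eq:sizes}
2m = v + h + k \qquad \text{and} \qquad s \leq k + h/2 .
\end{equation}
In particular $S_0 = 1$. Assume from now on that $m \geq 1$.

{\bf Step 1: Hubs.}
At each node, delete the components of the diagram that have no trivalent vertex. These are the struts and the {\em through strands}, which join an input to an output. Collapse the wheels. For each color, identify the remaining inputs of that color to one vertex, adding an isolated vertex if there are none. We call the vertices that come from wheels or colors {\em hubs}.

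Let $\gamma$ range over the components of the resulting graphs, at all nodes. Let $j_\gamma$ be the number of hubs of $\gamma$, and let $\beta_\gamma$ be its first Betti number. Since the marking is full, the vertices that are not hubs span a forest. Since we discarded trees with only outputs, $j_\gamma \geq 1$.

{\bf Step 2: A bound on the Betti numbers.}
Suppose that $\gamma$ comes from a subdiagram with $v_\gamma$ trivalent vertices, $a_\gamma$ inputs, and $o_\gamma$ outputs. That subdiagram has Euler characteristic $(a_\gamma + o_\gamma - v_\gamma)/2$. Collapsing and identifying adds $j_\gamma - a_\gamma$ to it. Therefore
\[
\beta_\gamma + j_\gamma - 1 = (v_\gamma + a_\gamma - o_\gamma)/2 .
\]
At a node $x$ with $s_x$ struts, counting the through strands by their inputs and by their outputs gives
\[
\sum_{y \text{ child of } x} (h_y - 1) - \sum_{\gamma \text{ at } x} a_\gamma = h_x - 2s_x - \sum_{\gamma \text{ at } x} o_\gamma .
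\]
Summing over $x$ yields $\sum_\gamma (a_\gamma - o_\gamma) = 2s - k - h$. With \eqref{Eq:sizes}, we obtain
\[
\sum_\gamma (\beta_\gamma + j_\gamma - 1) = m + s - k - h \leq m .
\]
Let $J$ be the largest $j_\gamma$, or $1$ if there are no components. Then
\begin{equation}
\label{Eq:betti}
\sum_\gamma \beta_\gamma \leq m + 1 - J .
\end{equation}

{\bf Step 3: Encoding.}
In each $\gamma$, choose a spanning tree which contains every edge that has no hub as an endpoint. Each of the $\beta_\gamma$ remaining edges ends at a hub. Detach it from that hub, leaving a new leaf. This turns $\gamma$ into a tree.

Now assemble a single rooted tree. Take one new vertex for each node $x$. Join it to one vertex of each component at $x$, and to a new leaf for each strut at $x$. If $x$ is not the root, also join it to the hub of color $x$ at its parent. Label each vertex by its kind: node, strut, color hub, wheel hub, trivalent vertex, output, or detached end. By \eqref{Eq:sizes}, this tree has $O(m)$ vertices. So there are at most $C_2^m$ such labeled plane trees, for an absolute constant $C_2$.

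To recover the shape from such a tree, we need only reattach each detached end to a hub of its own component. Indeed, condition (1) of Definition \ref{D:expression} then determines the through strands, working from the leaves to the root. By \eqref{Eq:betti}, there are at most $J^{m+1-J}$ ways to reattach. Since $J^J \geq J!$, we conclude that
\[
S_m \leq C_2^m \sum_{J=1}^{m+1} J^{m+1-J} \leq C_2^m (m+1) \sum_{J \geq 1} \frac{J^m}{J!} \leq C_1^m \, b_m . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
By \eqref{Eq:reduction}, Lemma \ref{L:wheels}, and Proposition \ref{P:count}, we have $\dim ev^*(\T_n) \leq (n+1) C_1^n b_n$. The inequality $(J \log n)^n/n! \leq n^J$ gives
\[
b_n \leq \sum_{J \geq 1} \frac{J^n}{J!} \leq \frac{n!}{(\log n)^n} \sum_{J \geq 1} \frac{n^J}{J!} \leq \frac{n! \, \exp(n)}{(\log n)^n} . \qedhere
\]
\end{proof}

\section{The kernel of the evaluation map}
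\label{S:applications}

It remains to prove Theorem \ref{T:B}. In Section \ref{S:euler}, we estimate one of Turchin's Euler characteristics for long knots modulo immersions. In Section \ref{S:proof-B}, we transfer the estimate to $\K$ and compare it with Theorem \ref{T:A}.

\subsection{An Euler characteristic}
\label{S:euler}

Let $\overline{E}_r$ be the cohomology spectral sequence for long knots modulo immersions in $\R^3$ \cite{Sinha:Operads}. Let $\overline{d}_n$ be the total dimension of its second page in order $n$. We write $B_n$ for the Bernoulli numbers.

\begin{lemma}
\label{L:euler}
For $n \geq 4$, we have $\overline{d}_n \geq |B_n|/n - 2n \cdot 8^n n^{n/2}$.
\end{lemma}

\begin{proof}
The algebra $H^*\Conf_p(\R^3)$ is generated by classes $g_{ij} = -g_{ji}$ of degree two, modulo their squares and the Arnold relations \cite{Cohen}. With the conventions $g_{ii} = g_{0i} = 0$, it is a functor of the pointed set $\{0, 1, \dots, p\}$. In order $n$, the page $\overline{E}_2$ is the homology of the value of $H^{2n}\Conf_\bullet(\R^3)$ on the simplicial circle. The normalized complex has terms $N_p$, spanned by the monomials that involve all $p$ indices. They vanish unless $1 \leq p \leq 2n$.

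The first Eulerian idempotent splits off a summand of this complex \cite{Loday, Turchin:Hodge}. By Hanlon's character formula \cite{Hanlon}, the Euler characteristic of that summand is
\begin{equation}
\label{Eq:euler}
\sum_{p} \frac{(-1)^p}{p} \sum_{d \mid p} \mu(d) \operatorname{sgn}(\sigma_{p,d}) \tr(\sigma_{p,d} \mid N_p),
\end{equation}
where $\sigma_{p,d}$ is a permutation with $p/d$ cycles of length $d$. Its absolute value is at most $\overline{d}_n$.

We first evaluate the terms with $d=1$. The polynomial $f(x) := \sum_p \binom{x}{p} \dim N_p$ satisfies
\[
f'(0) = \sum_p \frac{(-1)^{p-1}}{p} \dim N_p .
\]
At a positive integer $x$, its value is $\dim H^{2n}\Conf_x(\R^3)$, the $n$-th elementary symmetric function of $0, 1, \dots, x-1$. The $i$-th power sum of these numbers is a polynomial in $x$ with value $0$ and derivative $B_i$ at $x=0$. Products of two or more power sums thus do not contribute to $f'(0)$, and Newton's identities give $f'(0) = (-1)^{n-1}B_n/n$.

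Now let $d \geq 2$ and $p = rd \leq 2n$. The character of the cohomology of configuration space \cite{Hanlon, Turchin:Hodge} is given by
\[
\sum_i \tr\bigl(\sigma_{p,d} \mid H^{2i}\Conf_p(\R^3)\bigr) \, y^i = \prod_{l=0}^{r-1} \Bigl( l d\, y^d + \sum_{c \mid d} \mu(d/c) \, y^{d-c} \Bigr).
\]
On the circle $|y| = n^{-1/2}$, each factor has absolute value at most $4$, and $r \leq n$. So the coefficient of $y^n$ has absolute value at most $4^n n^{n/2}$. The cohomology splits equivariantly according to the set of indices that occur. Inclusion--exclusion over the $2^r$ unions of cycles therefore gives $|\tr(\sigma_{p,d} \mid N_p)| \leq 8^n n^{n/2}$. Hence the terms of \eqref{Eq:euler} with $d \geq 2$ contribute at most $2n \cdot 8^n n^{n/2}$ in absolute value.
\end{proof}

\subsection{Comparison of the two estimates}
\label{S:proof-B}

\begin{proof}[Proof of Theorem \ref{T:B}]
Choose an odd $d > 2n+3$. The second pages for long knots $\K_d$ and for long knots modulo immersions $\overline{\K}_d$ in $\R^d$ are those for $\R^3$, with a class of order $m$ and degree $k$ moved to degree $m(d-3) + k$. So the classes of order at most $n$ are those in degrees below $(n+1)(d-3)$. Both spectral sequences converge and collapse \cite{LTV}, and $\overline{\K}_d \simeq \K_d \x \Omega^2 S^{d-1}$ \cite{Sinha:Operads}. The algebra $H^*\Omega^2 S^{d-1}$ is free on generators of degrees $d-3$ and $2d-5$, so it has dimension at most $2n+2$ in this range. By \eqref{Eq:collapse},
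\[
\overline{d}_n \leq (2n+2) \dim \T_n .
\]
For even $n$, we have $|B_n| \geq 2 \cdot n!/(2\pi)^n$, which dominates the error term in Lemma \ref{L:euler}. Since $2\pi < 7$ and $\T_{n-1} \subset \T_n$, it follows that $\dim \T_n \geq n!/7^n$ for all large $n$. The estimate for the kernel now follows from Theorem \ref{T:A}.

The product on $\T$ is the shuffle product, which is graded-commutative and respects the order filtration. The associated graded algebra $E_2$ is a connected Hopf algebra \cite{Turchin:OneTerm}, hence a free graded-commutative algebra. Lifts of homogeneous generators therefore generate $\T$ freely, and the monomials of order at most $n$ form a basis of $\T_n$.

Suppose that $\ker ev^*$ lies in a proper ideal generated by finitely many elements. These involve only finitely many generators, say $r$ of them. The subalgebra $\T'$ on the other generators meets that ideal trivially, so $ev^*$ is injective on $\T'$. There are at most $(n+1)^r$ monomials of order at most $n$ in the $r$ omitted generators. Thus
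\[
\dim ev^*(\T_n) \geq \dim (\T' \cap \T_n) \geq (n+1)^{-r} \dim \T_n ,
\]
which contradicts Theorem \ref{T:A} for large $n$.
\end{proof}

\begin{remark}
The count also bears on the proposal of Koytcheff and Zhang \cite[\S8]{KZ} to produce classes in higher dimensions by bracketing classes that come from chord diagrams. Applied to expressions with one node, the proofs in Section \ref{S:counting} bound the dimension of the space of chord diagrams of order $m$ by $C_1^m b_m$. We have $b_m b_{m'} \leq b_{m+m'}$, and there are only exponentially many ways to compose two binary operations and to distribute the order among the inputs. So for odd $d$, all products and iterated brackets of chord diagrams span a subspace of dimension at most $n!\,(C'/\log n)^n$ in orders at most $n$ of the homology spectral sequence for $\overline{\K}_d$, for some constant $C'$. By Lemma \ref{L:euler}, this is a vanishing proportion of its second page.
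\end{remark}

\section{Future directions}
\label{S:future}

Our proof compares two filtrations $G^m \subset F^m$ of $H_*\K^{fr}$, both of which lie in the filtration dual to the order. Suppose that all three agree after completion. Then the finite-type cohomology should be dual to the part of the second page that is generated by the diagram operations of Section \ref{S:inputs} and Connes' operator. That would be a version of Kontsevich's theorem in all degrees. We expect it to require a formality theorem compatible with both satellites and rotation, which we have not proved.

The count does not locate the kernel, and in particular it does not decide whether $ev^*$ is injective in degree one. We also have no reason to think that the bound in Theorem \ref{T:A} is close to the truth. It would be interesting to know whether the finite-type cohomology of $\K$ grows at most exponentially with the order.

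\end{document}
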